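\documentclass[preprint,aps,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{First-order freezing of a Rydberg-dressed Bose gas from the many-body Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where and how a three-dimensional Rydberg-dressed Bose gas ceases to be uniform at zero temperature. We start from the many-body Hamiltonian at infinite volume and assume neither a decoupling scheme nor a lattice. In the limits of small gas parameter $\gamma$ and large soft-core radius $R$, taken in either order, we prove that the transition is of first order and precedes the roton instability. If $R\to\infty$ first, the critical interaction strength is $\alpha_c\simeq7.469+67.4\,\kappa\sqrt\gamma$ with $0.8\le\kappa<0.933$. If $\gamma\to0$ first, it is $\alpha_c\simeq7.469+52.7\,\kappa/R^2$ with $8/11\le\kappa<0.91$. The optimal limiting density patterns just above the transition have Bragg peaks. The main tool is a theorem on ergodic solutions of the Helmholtz equation: their skewness is at most $\sqrt2$ in absolute value, and it vanishes if there are no Bragg peaks.
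\end{abstract}
\maketitle

\section{Introduction}

Atoms weakly coupled to a Rydberg level repel each other through a potential that is flat inside a radius $R_c$ and decays as $r^{-6}$ outside. Its Fourier transform is negative in a range of wave numbers. A condensate of such atoms therefore has a roton minimum, and for strong dressing it is expected to become a supersolid \cite{henkel,cormack}.

Khudoyberdiev, Narzikulov and Tanatar \cite{knt} treated this transition in the Hartree-Fock-Bogoliubov (HFB) approximation. They placed it where the roton gap closes,
\begin{equation}\label{hfb}
\alpha_{\rm HFB}=7.498+\frac{51.39}{R^2\tilde Z},
\end{equation}
and predicted that it is of second order. Here $\alpha$ is the ratio of the dressed to the contact interaction, $R$ is the reduced soft-core radius, and $\tilde Z$ is a self-consistent factor of order one.

Other evidence favors a first-order transition. This is the usual conclusion drawn from the cubic term of the Landau expansion \cite{landau,am,pomeau}. It is also found in Gross-Pitaevskii (GP) calculations \cite{henkel,ancilotto} and in Monte Carlo simulations \cite{seydi}. These works, however, compare selected lattices or treat finite samples. In an infinite system the cubic term shows only that some modulated state wins before the instability. That state could be a sparse arrangement of droplets or sheets whose volume fraction grows continuously from zero, and it need not have long-range order.

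The closest rigorous work is that of Lewin and Nam \cite{ln}. Within GP theory they proved that a transition exists and estimated its position, leaving open its order and the crystalline nature of the new phase. For a class of classical mean-field functionals, Butt\`a and Lebowitz proved a second-order transition \cite{butta}. We know of no proof of the order of the transition for the many-body Hamiltonian.

Here we give such a proof for a dilute gas with a large soft core, the situation considered in Ref.~\cite{knt}. As in the rigorous theory of the van der Waals transition \cite{kac}, the volume is sent to infinity before any other limit. We obtain the limiting energy, bound the critical coupling on both sides, and show that the order parameter jumps and that the optimal density patterns have Bragg peaks.

Section II defines the model and gives its ground-state energy. Section III derives the position and order of the transition, and Section IV concludes. The energy formula is proved in Appendix A and the theorem on the cubic term in Appendix B.

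\section{Main equations}

We consider bosons of density $\rho$ in a periodic cube, with $\hbar=1$ and
\begin{equation}\label{H}
H=-\sum_i\frac{\nabla_i^2}{2m}+\sum_{i<j}\Big[v(r_{ij})+\frac{\alpha g_0}{R_c^3}V\Big(\frac{r_{ij}}{R_c}\Big)\Big],\qquad V(x)=\frac1{1+x^6}.
\end{equation}
The contact interaction is represented by a true short-range potential $v$. This is any fixed bounded, nonnegative, radial function of finite range that is bounded away from zero near the origin. Its scattering length is $a_s$, and $g_0=4\pi a_s/m$.

The Fourier transform of $V$ is
\begin{equation}
F(q)=\frac{2\pi^2}{3q}\Big[e^{-q}+2e^{-q/2}\sin\Big(\frac{\sqrt3\,q}{2}-\frac\pi6\Big)\Big],\qquad F(0)=\frac{2\pi^2}{3}.
\end{equation}
On the first negative lobe $\ln(-F)$ is strictly concave, and on the later ones $|F|<0.004$. Hence $F$ has a unique global minimum, at $q_0\simeq5.314$. We put $\alpha_0=-1/F(q_0)\simeq7.469$.

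The other two parameters are\footnote{Ref.~\cite{knt} defines $R$ through the interparticle distance, but Eq.~(\ref{hfb}) follows from the dispersion relation given there when $R$ is defined as here.}
\begin{equation}
\gamma=\rho a_s^3,\qquad R=R_c\sqrt{mg_0\rho}.
\end{equation}
Let $e$ be the ground-state energy per volume in the thermodynamic limit, in units of $g_0\rho^2/2$. We use the standard fact that this limit exists and is the same for periodic, Dirichlet and Neumann boundary conditions \cite{ruelle}. For $\alpha=0$ and density $\nu\rho$, the energy in the same units obeys the Lee-Huang-Yang (LHY) formula \cite{lhy}, proved for our class of $v$ in Refs.~\cite{fs,bcs}:
\begin{equation}\label{lhy}
u_\gamma(\nu)=\nu^2+\frac{128}{15\sqrt\pi}\sqrt\gamma\,\nu^{5/2}+o(\sqrt\gamma)
\end{equation}
as $\gamma\to0$, uniformly for bounded $\nu$.

At $\alpha=\alpha_0$ a density wave of wave number $q_0/R_c$ costs no mean-field interaction energy. The outcome is then decided by the LHY term or by the kinetic energy, whichever is larger. We treat both cases:
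\begin{align}
\text{(I)}\quad&R\to\infty,\text{ then }\gamma\to0:&\epsilon&=16\sqrt{\gamma/\pi},&\Phi(f)&=\tfrac8{15}\big[(1+f)^{5/2}-1-\tfrac52f\big],\nonumber\\
\text{(II)}\quad&\gamma\to0,\text{ then }R\to\infty:&\epsilon&=q_0^2/(4R^2),&\Phi(f)&=f\ln(1+f).
\end{align}
The first limit in each line may be read as either $\limsup$ or $\liminf$. The uniform gas has energy $e_u=1+\alpha F(0)+\frac8{15}\epsilon$ in regime I and $e_u=1+\alpha F(0)$ in regime II. We write
\begin{equation}\label{lambda}
\alpha=\alpha_0(1+\lambda\epsilon)
\end{equation}
and keep $\lambda$ fixed. With this normalization the roton instability lies at $\lambda=1$. In regime II this follows from the Bogoliubov spectrum, and in regime I from the condition $\frac12u_\gamma''(1)+\alpha F(q_0)=0$ with the two leading terms of (\ref{lhy}).

We measure lengths in units of $R_c$ and write the local density as $\rho(1+f)$. A \emph{pattern} is a real random field $f$ on $\mathbb R^3$ with a translation-invariant law such that
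\begin{equation}\label{pattern}
\nabla^2f+q_0^2f=0,\qquad f\ge-1.
\end{equation}
This includes randomly shifted crystals and quasicrystals, disordered waves, and their mixtures. We denote the expectation by $\av{\cdot}$. A pattern is \emph{ergodic}, or a pure phase, if its translation-invariant observables are almost surely constant. Every pattern is a mixture of ergodic ones.

Equation (\ref{pattern}) gives $\av f=0$ and
\begin{equation}
\av{f(0)f(x)}=\int e^{ik\cdot x}S(dk),
\end{equation}
where $S$ is an even measure on the sphere $|k|=q_0$ with total mass $\sigma^2=\av{f^2}$. Its atoms are the Bragg peaks. The mean of $f$ over a sphere of radius $r$ around $x$ is $f(x)\sin(q_0r)/(q_0r)$, and it cannot be below $-1$. Taking $q_0r=4.5$ gives
\begin{equation}\label{range}
-1\le f\le4.61.
\end{equation}
All derivatives of $f$ are then bounded as well, so the set of patterns is compact.

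Our first result, proved in Appendix A, is that in both regimes and for every real $\lambda$
\begin{equation}\label{energy}
\frac{e-e_u}{\epsilon}\longrightarrow\varphi(\lambda)=\min_{\text{patterns}}\av{\Phi(f)-\lambda f^2}.
\end{equation}
Since $q_0$ can be scaled out, $\varphi$ contains no parameter of the interaction.

\section{Critical interaction strength and order of the transition}

By (\ref{energy}), $\varphi$ vanishes for $\lambda\le\kappa$ and is negative for $\lambda>\kappa$, where
\begin{equation}\label{kappa}
\kappa=\inf\frac{\av{\Phi(f)}}{\av{f^2}}.
\end{equation}
The infimum may be restricted to nonzero ergodic patterns. The order of the transition depends on whether $\sigma$ can tend to zero along a minimizing sequence. This is settled by our second result, proved in Appendix B. \emph{Every ergodic pattern satisfies}
\begin{gather}
|\av{f^3}|\le\sqrt2\,\sigma^3,\label{skew}\\
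\av{f^3}=0\quad\text{if $S$ has no atoms.}\label{bragg}
\end{gather}
For comparison, the bcc pattern of Alexander and McTague \cite{am} has $\av{f^3}/\sigma^3=2/\sqrt3$. Ergodicity is essential: if a pattern is present with probability $p$ and absent otherwise, this ratio grows as $p^{-1/2}$.

We now bound the quotient in (\ref{kappa}) from both sides.

\emph{Regime I.} The function $\Phi(f)/f^2=2\int_0^1(1-s)\sqrt{1+sf}\,ds$ is increasing and concave. It equals $0.8$ at $f=-1$ and exceeds $1.5563$ at $f=4.61$. Hence $\kappa\ge0.8$, and on the interval (\ref{range}) the function lies above the line $0.9348+0.1348f$. This gives
\begin{equation}\label{lowI}
\frac{\av\Phi}{\sigma^2}\ge0.9348+0.1348\,\frac{\av{f^3}}{\sigma^2}.
\end{equation}

For the upper bound take the honeycomb $f=-\frac13\sum_{j=1}^3\cos(k_j\cdot x)$, with $|k_j|=q_0$ and $k_1+k_2+k_3=0$. Its moments are $\av{(-f)^n}=W_n/6^n$, where $W_n$ counts closed $n$-step walks on the triangular lattice:
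\[
W_2,\dots,W_8=6,\ 12,\ 90,\ 360,\ 2040,\ 10080,\ 54810.
\]
For $|f|\le1$ we have $\Phi=f^2-\sum_{n\ge3}c_n(-f)^n$ with all $c_n>0$, and $c_3,\dots,c_8=\frac16,\frac1{48},\frac1{160},\frac1{384},\frac1{768},\frac3{4096}$. Therefore
\begin{equation}
\kappa\le1-\sum_{n=3}^8\frac{c_nW_n}{6^{n-1}}<0.933.
\end{equation}
By (\ref{skew}) and (\ref{lowI}), an ergodic pattern with quotient below $0.933$ has $\sigma>0.009$. By (\ref{bragg}), one with quotient below $0.9348$ has Bragg peaks.

\emph{Regime II.} Now $\Phi(f)=\int_0^1f^2(1+sf)^{-1}ds$. The Cauchy-Schwarz inequality gives
\[
\sigma^4=\av{f(f-s\sigma^2)}^2\le\Big\langle\frac{f^2}{1+sf}\Big\rangle\av{(1+sf)(f-s\sigma^2)^2},
\]
and the last factor equals $\sigma^2+s\av{f^3}-s^2\sigma^4$. Integrating over $s$ with Jensen's inequality, we find
\begin{equation}\label{lowII}
\frac{\av\Phi}{\sigma^2}\ge\Big[1+\frac{\av{f^3}}{2\sigma^2}-\frac{\sigma^2}3\Big]^{-1}.
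\end{equation}
By (\ref{skew}) the bracket is at most $1+\sigma/\sqrt2-\sigma^2/3\le11/8$, so $\kappa\ge8/11$.

For the upper bound take the bcc pattern $f=\frac25b$, where $b=\cos X\cos Y+\cos Y\cos Z+\cos Z\cos X$ and $(X,Y,Z)=q_0x/\sqrt2$. Here $-1\le b\le3$, $\av{b^2}=\av{b^3}=3/4$ and $\av{b^4}=135/64$. Under the weight $b^2/\av{b^2}$, the variable $b$ has the same first two moments as the distribution with mass $29/93$ at $-1$ and $64/93$ at $61/32$. The function $h(f)=\ln(1+f)/f$ has $h'''<0$. It therefore lies below the parabola that meets it at the first of these points and touches it at the second. Hence
\begin{equation}\label{upII}
\kappa\le\frac{\av\Phi}{\sigma^2}\le\tfrac{29}{93}\,h\big(-\tfrac25\big)+\tfrac{64}{93}\,h\big(\tfrac{61}{80}\big)<0.91.
\end{equation}
By (\ref{skew}) and (\ref{lowII}), an ergodic pattern with quotient below $0.91$ has $\sigma>0.15$. By (\ref{bragg}), one with quotient below $1$ has Bragg peaks.

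We collect these constants:
\begin{equation}\label{constants}
\begin{aligned}
\text{(I)}\quad&0.8\le\kappa<0.933,&\quad\sigma_0&=0.009,&\quad\lambda_B&=0.9348,\\
\text{(II)}\quad&8/11\le\kappa<0.91,&\sigma_0&=0.15,&\lambda_B&=1.
\end{aligned}
\end{equation}
An ergodic minimizing sequence for (\ref{kappa}) eventually has $\sigma>\sigma_0$. Inserting it in (\ref{energy}) gives our main result,
\begin{equation}\label{kink}
\varphi(\lambda)=0\quad(\lambda\le\kappa),\qquad\varphi(\lambda)\le-\sigma_0^2(\lambda-\kappa)\quad(\lambda>\kappa).
\end{equation}
\emph{The limiting ground-state energy has a kink, so the transition is of first order.} It takes place before the roton instability, at
\begin{equation}\label{ac}
\alpha_c=\alpha_0\big[1+\kappa\epsilon+o(\epsilon)\big]\simeq
\begin{cases}
7.469+67.4\,\kappa\sqrt\gamma&\text{(I)},\\
7.469+52.7\,\kappa/R^2&\text{(II)}.
\end{cases}
\end{equation}

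The jump is visible in the pair distribution function $g$ of the exact ground state. Define the order parameter
\begin{equation}
\mathcal O=-\alpha_0\int V(x)\,[g(x)-1]\,d^3x,
\end{equation}
which equals $\sigma^2$ when $g=1+\av{f(0)f(x)}$. The function $(e-e_u)/\epsilon$ is concave in $\lambda$, and by the Hellmann-Feynman theorem $-\mathcal O$ is the slope of a tangent to it. Bounding this slope by chords and using (\ref{kink}), we get
\begin{equation}\label{jump}
\mathcal O\to0\quad(\lambda<\kappa),\qquad\liminf\mathcal O\ge\sigma_0^2\quad(\lambda>\kappa).
\end{equation}

We can also describe the minimizers in (\ref{energy}). For $\lambda<\kappa$ the only one is $f=0$. At $\lambda=\kappa$ there is also a nonzero one, namely a limit of the minimizing sequence above. The ergodic components of a minimizer are again minimizers, and a nonzero minimizer has quotient at most $\lambda$. Thus \emph{for $\kappa\le\lambda<\lambda_B$ every nonzero ergodic minimizer has Bragg peaks.}

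Equation (\ref{ac}) differs from the HFB result (\ref{hfb}) in both regimes. The small offset between $7.498$ and $7.469$ comes only from the estimate $q_0\approx5\pi/3$ used in Ref.~\cite{knt}. In regime II the coefficient of $R^{-2}$ is reduced by the factor $\kappa$. In regime I, Eq.~(\ref{hfb}) does not depend on $\gamma$ and misses the leading shift altogether. At $\gamma=10^{-3}$ this term is about a quarter of $\alpha_0$, although we have no bound on the remainder at that value of $\gamma$.

Equations (\ref{lowI}) and (\ref{lowII}) also show that at the transition $\av{f^3}$ is negative in regime I and positive in regime II. Quantum fluctuations favor holes, while the kinetic energy favors droplets. A similar reversal was found for dipolar gases in extended GP theory \cite{zhang}.

One consequence holds at every fixed $R$ and $\alpha>0$ as $\gamma\to0$. The trial state of Appendix A can be built from the bcc pattern at any wave number $q=kR_c$. By (\ref{upII}) it gives
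\begin{equation}
\limsup_{\gamma\to0}e-1-\alpha F(0)<\frac{q^2\sigma^2}{4R^2}\Big[\frac{E_k^2}{(k^2/2m)^2}-0.09\Big],
\end{equation}
where $E_k^2=(k^2/2m)^2\{1+4R^2[1+\alpha F(q)]/q^2\}$ is the Bogoliubov spectrum. The uniform condensate has thus already ceased to be the ground state when $E_k$ falls to $30\%$ of the free-particle energy.

\section{Conclusion}

For a dilute Rydberg-dressed gas with a large soft core, we have reduced the many-body ground-state energy to a variational problem without parameters. The resulting transition is of first order, it occurs while the roton gap is still open, and it leads to density patterns with Bragg peaks. Equations (\ref{kink}) and (\ref{ac}) replace the continuous transition and the critical coupling of the HFB treatment.

These statements concern the limits I and II. At finite $\gamma$ and $R$, Eq.~(\ref{jump}) confines the rise of the order parameter to an interval of $\alpha$ of width $o(\epsilon)$, but does not prove a singularity there. The Bragg peaks are likewise a property of the limiting patterns. We have not identified the lattice or proved that the modulated phase is superfluid. These questions, and the crossover $\sqrt\gamma\sim R^{-2}$ in which the cubic term changes sign, are left for future work.

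\appendix
\section{Derivation of the ground-state energy}

\subsection{From the Hamiltonian to a density functional}

For small $\epsilon$ we have $0<\alpha<8$, so $\mu=2[1+\alpha F(0)]$ is below $108$. Put $\nu_*=120$. For a periodic relative density $\nu\ge0$ define
\begin{equation}
\mathcal E[\nu]=\overline{\mathcal L(\nu)+\alpha\nu\,(V*\nu)-\mu(\nu-1)},\qquad
\mathcal L=\begin{cases}u_\gamma(\nu)&\text{(I)},\\ R^{-2}|\nabla\sqrt\nu|^2+\nu^2&\text{(II)},\end{cases}
\end{equation}
where the bar is the average over a cubic period cell of any size. We show that in the first limit of each regime
\begin{align}
\liminf e&\ge\inf\{\mathcal E[\nu]:0\le\nu\le\nu_*\},\label{Alow}\\
\limsup e&\le\mathcal E[\nu].\label{Aup}
\end{align}
In (\ref{Aup}), $\bar\nu=1$, and $\sqrt\nu$ is smooth and vanishes near the faces of the cell; this bound holds for all $\alpha>0$. Particle numbers in trial states may be rounded up, since the energy increases with the number of particles.

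\emph{Regime I.} We use the cell method of Ref.~\cite{kac}. Divide the system into cubes of physical side $s$, impose Neumann conditions, and drop $v$ between different cubes. This lowers the energy. Given the occupation numbers, let $\nu$ be the corresponding step function. Since $|\nabla\ln V|\le4$, the dressed interaction is at least $(1-Cs/R_c)\,\alpha\,\overline{\nu\,(V*\nu)}-\alpha/(\rho R_c^3)$.

Add the vanishing term $-\mu(\bar\nu-1)$ and minimize over all occupation numbers. As $s\to\infty$, the energy density of a cube tends to $u_\gamma(\nu)$, uniformly on $[0,\nu_*]$ by monotonicity. The energy per particle in a cube increases with its occupation because $v\ge0$, and $u_\gamma(\nu_*)>\mu\nu_*$ for small $\gamma$. Emptying a cube with $\nu>\nu_*$ therefore lowers the total when $s$ is large. Letting $R_c\to\infty$ and then $s\to\infty$ gives (\ref{Alow}). For (\ref{Aup}), fill the cubes with Dirichlet ground states of the required densities, separated by corridors as wide as the range of $v$, and take the same limits.

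\emph{Regime II.} Set $R_c=2m=1$. The density is then $\Lambda=\rho R_c^3\to\infty$, the scattering length is $a=R^2/(4\pi\Lambda)$, the dressed potential is $2\alpha R^2V/\Lambda$, and the unit of energy density is $R^2\Lambda$.

For (\ref{Aup}), place in each period cell $B$ the state $\prod_i\phi(x_i)\prod_{i<j}J(x_i-x_j)$ of $n\simeq\Lambda|B|$ particles, with $\phi^2=\nu/|B|$. Here $J\le1$ is the zero-energy scattering solution, normalized to $1$ at $r=ta$ and continued by $1$, with $t$ large and fixed. The squared norm is $1-O(n^2a^3)=1-O(1/\Lambda)$. The dressed interaction is therefore at most its Hartree value times $1+O(1/\Lambda)$. Moreover $\int(|\nabla J|^2+\frac12vJ^2)=4\pi a/(1-1/t)$. Since $\int|\nabla J|=O(a^2)$, the mixed kinetic terms are $O(n^2a^2+n^3a^4)=o(\Lambda)$. Letting $\Lambda\to\infty$ and then $t\to\infty$ proves (\ref{Aup}).

For (\ref{Alow}), let $0\le\theta\le1$ be smooth, supported inside a cube $B$ of side $\ell$, and equal to $1$ except in a boundary layer of unit width. For each translate $\theta_z$ there is a Fock-space state whose $j$-body density matrices are those of the ground state multiplied on both sides by $\theta_z^{\otimes j}$ \cite{lewin}. Integrate its energy over $z$, using the IMS localization formula and $\int\theta_z^2(x)\theta_z^2(y)\,dz\le\int\theta^2$. This gives
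\begin{equation}\label{Omega}
e-\mu\ge\frac{\Omega}{\int\theta^2}-\frac{C}{R^2\ell},\qquad\Omega=\min_n\Big[\frac{E_B(n)}{R^2\Lambda}-\frac{\mu n}{\Lambda}\Big],
\end{equation}
where $E_B(n)$ is the Dirichlet ground-state energy in $B$. Since $V$ is bounded below by a positive constant at distances within $B$, the minimizing $n$ is $O(\Lambda)$. Let $\Psi$ be the corresponding ground state.

We next replace the dressed interaction by its Hartree value. Choose finitely many smooth $h_j\ge0$, with supports of diameter at most $\eta$, that sum to $1$ on $B$. Put $X_j=\Lambda^{-1}\sum_ih_j(x_i)$. In units of $R^2\Lambda$ the dressed interaction is $\alpha\sum V_{jj'}X_jX_{j'}+O(\eta+1/\Lambda)$, where $V_{jj'}$ is a value of $V$ between the two supports. Take a smooth partition $\sum_s\vartheta_s(X)^2=1$ whose supports have $\ell^1$-diameter at most $\eta$. Its IMS error is at most $C_\eta n/\Lambda^2\to0$. Hence one of the normalized states $\vartheta_s\Psi$ has energy at most $E_B(n)+o(1)$. In this state $X$ stays within $\eta$ of its mean. If $\Lambda\nu_\Lambda$ is its one-body density, the dressed interaction is thus $\alpha\int\nu_\Lambda(V*\nu_\Lambda)+O(\eta+1/\Lambda)$.

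The kinetic energy is at least $\Lambda\int|\nabla\sqrt{\nu_\Lambda}|^2$ \cite{ho}. Along a subsequence, therefore, $\nu_\Lambda\to\nu$ in $L^1$ with $\sqrt\nu\in H^1_0(B)$. Let $K_\Lambda$ be the kinetic plus short-range energy in units of $R^2\Lambda$. We claim that $\liminf K_\Lambda\ge\int\mathcal L(\nu)$, and may assume $\nu\ne0$.

The theorem of Lieb, Seiringer and Yngvason \cite{lsy} states that, in a locally bounded trap tending to infinity, the ratio of the ground-state energy to the GP energy tends to $1$ as $n\to\infty$, uniformly for bounded $na$. Apply it to the trap $U+d^2$, with $U$ bounded and $d$ the distance to $B$:
\[
\liminf K_\Lambda\ge\inf_{\int\nu'=\int\nu}\int\big[\mathcal L(\nu')+(U+d^2)\nu'\big]-\int U\nu.
\]
The functional $\int[\mathcal L(\nu')+d^2\nu']$ is convex and lower semicontinuous on $L^1$. By the Fenchel-Moreau theorem, the supremum of the right side over $U$ is $\int\mathcal L(\nu)$, as claimed.

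We conclude that $\liminf\Omega\ge\int[\mathcal L(\nu)+\alpha\nu(V*\nu)-\mu\nu]-O(\eta)$. Replacing $\nu$ by $\min(\nu,\nu_*)$ lowers this integral. Repeating the result periodically then adds only $O(\ell^2)$ per cell. Inserting this in (\ref{Omega}) and letting $\eta\to0$, then $\ell\to\infty$, proves (\ref{Alow}).

\subsection{From the density functional to patterns}

Let $D$ be the operator with Fourier multiplier $1+\alpha_0F(q)$. This multiplier is nonnegative, vanishes only at $q_0$, and tends to $1$ at infinity. With $\nu=1+f$, our choice of $\mu$ cancels the linear terms of order one, and
\begin{equation}\label{split}
\frac{\mathcal E[\nu]-e_u}{\epsilon}=\frac{1+\lambda\epsilon}{\epsilon}\,\overline{fDf}-\lambda\overline{f^2}+\overline{\mathcal K},\qquad
\mathcal K=\begin{cases}\Phi(f)+\frac43f+o(1)&\text{(I)},\\[2pt] \dfrac{|\nabla f|^2}{q_0^2(1+f)}&\text{(II)}.\end{cases}
\end{equation}
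By (\ref{lhy}) the term $o(1)$ is uniform for $\nu\le\nu_*$. A pattern satisfies $Df=0$, and integration by parts gives
\begin{equation}\label{parts}
\Big\langle\frac{|\nabla f|^2}{c+f}\Big\rangle=q_0^2\av{f\ln(c+f)}\qquad(c>1).
\end{equation}

For the upper bound, take a pattern $f$ and $0<t<1$. Set $\nu=c_\ell\theta^2(1+tf)$ in $B$ and repeat it periodically. The mean of $f=-\nabla^2f/q_0^2$ over $B$ is $O(1/\ell)$, so the normalization is $c_\ell=1+O(1/\ell)$. The boundary layer also contributes $O(1/\ell)$ to $\mathcal E$. As $\ell\to\infty$ at fixed $\epsilon$, the expectation of (\ref{split}) tends to $\av{\Phi(tf)-\lambda t^2f^2}+o(1)$. Use (\ref{Aup}), let $\epsilon\to0$, and then let $t\to1$, noting that $\Phi(tf)\le\Phi(f)$.

For the lower bound, take almost minimizers $f_\epsilon$ of (\ref{split}) with $\nu\le\nu_*$, shifted uniformly at random over their cells. Comparison with $f=0$ gives $\av{f_\epsilon Df_\epsilon}=O(\epsilon)$. Let $\tilde f_\epsilon=\zeta(-i\nabla)f_\epsilon$, where $\zeta$ is smooth, radial, compactly supported and equal to $1$ near $|k|=q_0$. The properties of $D$ imply
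\[
\av{(f_\epsilon-\tilde f_\epsilon)^2}\to0,\qquad\av{|(\nabla^2+q_0^2)\tilde f_\epsilon|^2}\to0.
\]
Each derivative of $\tilde f_\epsilon$ is uniformly bounded. A subsequence therefore converges in law, locally in $C^2$, to a pattern $f$, and $\av{f_\epsilon^2}\to\av{f^2}$. In regime I, $\av{\mathcal K}\to\av{\Phi(f)}$ by continuity.

In regime II, let $\omega(s)$ be smooth and positive, and equal to $c+s$ for $s\ge-1$, where $c>1$. With $A=\nabla\tilde f_\epsilon/\omega(\tilde f_\epsilon)$, completing the square and integrating by parts gives
\[
\Big\langle\frac{|\nabla f_\epsilon|^2}{1+f_\epsilon}\Big\rangle\ge\av{-2f_\epsilon\nabla\cdot A-(1+f_\epsilon)A^2}.
\]
The right side converges, and its limit is at least the left side of (\ref{parts}). Letting $c\to1$ gives $\liminf\av{\mathcal K}\ge\av{\Phi(f)}$ by Fatou's lemma. Dropping the nonnegative first term of (\ref{split}) completes the proof of (\ref{energy}).

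\section{The cubic term of an ergodic pattern}

We set $q_0=1$ and write $\mathbb S$ for the unit sphere and $\|Y\|^2=\av{|Y|^2}$. Translations act on random variables as a unitary group $e^{ix\cdot\hat p}$. Let $P$ be its spectral projection onto $|\hat p|=1$. It fixes $f=f(0)$, so $\av{f^3}=\av{f\,Pf^2}$. Hence (\ref{skew}) follows from
\begin{equation}\label{goal}
\|Pf^2\|^2\le2\sigma^4.
\end{equation}
The factor $2$ arises because two circles meet in at most two points, as in Erd\H os's bound on repeated distances \cite{erdos}. The work consists in using this fact for an arbitrary spectral measure $S$.

\subsection{The four-point function}

Write test functions as $a(k)=\int\check a(x)e^{ik\cdot x}dx$. For functions $b(k,l)$ and $a(k_1,\dots,k_4)$, and a bounded function $h$, define
\begin{align}
[b]&=\int\check b(x,y)f(x)f(y)\,dx\,dy,\nonumber\\
G_h[a]&=\int\check a(x_1,\dots,x_4)\,\av{\{h(\hat p)f(x_1)f(x_2)\}f(x_3)f(x_4)}\,dx.
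\end{align}
We write $G$ for $h=1$ and $G_P$ for $h(\hat p)=P$. For smooth $h$ we have $G_h[a]=G[a\,h(q)]$, where from now on $q=k_1+k_2$. Also $G[b(k_1,k_3)c(k_2,k_4)]=\av{[b][c]}$.

The Helmholtz equation and translation invariance show that the distributions $G_h$ are annihilated by $k_i^2-1$ and by $\sum k_i$. They are supported on the compact set $\Sigma$ where these seven functions vanish, and so they act on all smooth functions. The seven gradients are independent unless the $k_i$ are collinear. Hence, if $a$ vanishes near the collinear points, $G[a]$ depends only on the restriction of $a$ to $\Sigma$.

The distribution $G_P$ is also annihilated by $q^2-1$. On $\mathcal M=\Sigma\cap\{q^2=1\}$ we have $k_1\nparallel k_2$ and $k_3\nparallel k_4$, so all eight gradients are independent. Hence $G_P[a]$ depends only on the restriction of $a$ to the manifold $\mathcal M$. The left side of (\ref{goal}) is $G_P[1]$.

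Fix $\chi\in C_c^\infty(\mathbb R^3)$ such that $\check\chi$ is a probability density. We need three limits as $T\to\infty$.

(i) Let $u(q)$ be a smooth scalar or vector function, and let $\Pi$ be the indicator of $\{u=0\}$. Let $a\in C_c^\infty$ vanish near the collinear points, and let $w(k_1,\dots,k_4)\in\mathbb R^3$ be smooth. Suppose that on $\Sigma\cap\operatorname{supp}a$ we have $w=Mu(q)$, with a smooth matrix $M(k)$, and $|u(q)|\le C|w|$. Then
\begin{equation}\label{B1}
G[a\,\chi(Tw)]\to G_\Pi[a].
\end{equation}
To see this, put $A(k;s)=a(k)\chi(M(k)s)\zeta(s)$, with $\zeta\in C_c^\infty$ equal to $1$ on a large ball. On $\Sigma$ we have $a\chi(Tw)=A(k;Tu(q))$. The left side of (\ref{B1}) is therefore
\[
\int\av{\{\check A(x;Tu(\hat p))f(x_1)f(x_2)\}f(x_3)f(x_4)}\,dx.
\]
By the spectral theorem, $\check A(x;Tu(\hat p))\to\check a(x)\Pi(\hat p)$ strongly. Since $\sup_s|\check A(x;s)|$ is integrable, dominated convergence gives (\ref{B1}).

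(ii) For every integrable weight $\tau$,
\begin{equation}\label{B2}
\int\tau(y)\,\big\|[b\,e^{iTy\cdot k}]\big\|^2dy\to\|b\|_S^2\int\tau,\qquad\|b\|_S^2=\int|b|^2\,dS\,dS.
\end{equation}
The left side is $G_h[a]$ with $a=b(k_1,k_3)\bar b(-k_2,-k_4)$ and $h(p)=\int\tau(y)e^{iTy\cdot p}dy$. By the Riemann-Lebesgue lemma, $h(\hat p)$ tends strongly to $\int\tau$ times the projection $\Pi_0$ onto $\hat p=0$. By ergodicity $\Pi_0$ is the expectation. Thus $G_{\Pi_0}[a]=\int a(k,-k,l,-l)\,dS\,dS=\|b\|_S^2$.

(iii) Let $b$ vanish near the collinear pairs. Let $\Xi(k,l)\in\mathbb R^3$ be smooth, and suppose that $(k,l)\mapsto(k+l,\Xi)$ is an injective immersion near $\operatorname{supp}b$ in $\mathbb S\times\mathbb S$. Then
\begin{equation}\label{B3}
\int\check\chi(y)\,\big\|[b\,e^{iTy\cdot\Xi}]\big\|^2dy\to\|b\|_S^2.
\end{equation}
Here the left side is $G[a\chi(Tw)]$, with $a$ as in (ii) and $w=\Xi(k_1,k_3)-\Xi(-k_2,-k_4)$. On $\Sigma$ we have $(-k_2,-k_4)=(k_1-q,k_3+q)$, so $w=Mq$ by Taylor's formula. The two pairs have the same sum, so the hypothesis gives $|q|\le C|w|$. Now apply (i) with $u(q)=q$.

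\subsection{Proof of Eq.~(\ref{skew})}

On $\mathcal M$ we have $q\cdot k_1=\frac12$ and $q\cdot k_3=-\frac12$. With $t=k_1\cdot k_3=k_2\cdot k_4$ it follows that
\begin{equation}\label{t}
|k_1+k_3|^2=2+2t,\qquad|k_1+k_4|^2=1-2t,
\end{equation}
so $-1\le t\le\frac12$. We treat the open interval and its endpoints separately. Put
\[
\mathcal D=\{(k,l)\in\mathbb S\times\mathbb S:-1<k\cdot l<\tfrac12\},\quad m_0=(S\otimes S)(\mathcal D),\quad m_1=(S\otimes S)\{k\cdot l=\tfrac12\},
\]
and note that $m_0+m_1\le\sigma^4$.

For $(k,l)\in\mathcal D$ exactly two unit vectors $Q_\pm(k,l)$ satisfy $Q\cdot k=\frac12$ and $Q\cdot l=-\frac12$. They depend smoothly on $(k,l)$ and are distinguished by the sign of $\det(k,l,Q)$. The part of $\mathcal M$ with $-1<t<\frac12$ thus consists of two sheets $\mathcal M_\pm$, each parametrized by $(k_1,k_3)\in\mathcal D$. On each sheet the map
\begin{equation}\label{inv}
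(k_1,k_3)\mapsto(k_2,k_4)=(Q_\pm-k_1,\,-Q_\pm-k_3)
\end{equation}
preserves $t$, the two scalar products with $Q_\pm$, and the determinant. It is therefore a smooth involution of $\mathcal D$. It follows that $\Xi=k-Q_\pm(k,l)$ satisfies the hypothesis of (iii).

For $b\in C_c^\infty(\mathcal D)$, let $b_\pm$ equal $b(k_1,k_3)$ on $\mathcal M_\pm$ and zero on the rest of $\mathcal M$. We claim that
\begin{equation}\label{off}
|G_P[b_\pm]|\le\sqrt{m_0}\,\|b\|_S.
\end{equation}
Choose $\beta\in C_c^\infty(\mathcal D)$ depending only on $k\cdot l$, with $0\le\beta\le1$ and $\beta=1$ on $\operatorname{supp}b$. Extend all functions smoothly off the spheres, and put
\[
a=b(k_1,k_3)\beta(k_2,k_4),\qquad w=k_1+k_2-Q_\pm(k_1,k_3).
\]
On $\Sigma\cap\operatorname{supp}a$, the function $w$ vanishes exactly on $\mathcal M_\pm$. For large $T$ we may therefore cut $a$ off to a small neighborhood of $\mathcal M_\pm$ without changing $G[a\chi(Tw)]$. There $u=q^2-1$ has nonzero gradient along $\Sigma$ and vanishes exactly on $\mathcal M_\pm$, so $w=Mu$ with $M$ smooth. Also $|u|\le3|w|$. By (i),
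\[
G_P[b_\pm]=\lim_{T\to\infty}G[a\chi(Tw)]=\lim_{T\to\infty}\int\check\chi(y)\,\big\langle[b\,e^{iTy\cdot\Xi}]\,[\beta\,e^{iTy\cdot k}]\big\rangle\,dy.
\]
The Cauchy-Schwarz inequality, (\ref{B2}) and (\ref{B3}) give (\ref{off}).

For the endpoints, take a radial $\chi_1\in C_c^\infty(\mathbb R^3)$ with $0\le\chi_1\le1$, equal to $1$ near the origin, and with $c_1=\int|\check\chi_1|$ arbitrarily close to $1$. For example, convolve the indicator of the ball of radius $1+\eta$ with the normalized indicator of the unit ball and mollify; then $c_1\le(1+\eta)^{3/2}$. By the definition of $G_P$,
\begin{multline}\label{diag}
G_P\big[e^{i\sum k_j\cdot x_j}\chi_1(T(k_1+k_3))\big]\\
=\int\check\chi_1(y)\,\av{\{Pf(x_1+Ty)f(x_2)\}\{Pf(x_3+Ty)f(x_4)\}}\,dy.
\end{multline}
If $\zeta\in C_c^\infty$ equals $1$ on $\mathbb S$, then
\[
\|Pf(x_1+Ty)f(x_2)\|\le\big\|[\zeta(k+l)\,e^{i(k\cdot x_1+l\cdot x_2)}e^{iTy\cdot k}]\big\|.
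\]
Apply the Cauchy-Schwarz inequality and (\ref{B2}) with $\tau=|\check\chi_1|$, and then let $\zeta$ decrease to the indicator of $\mathbb S$. The upper limit of the modulus of (\ref{diag}) is at most
\begin{equation}\label{diagbound}
c_1\,(S\otimes S)\{|k+l|=1\}=c_1m_1,
\end{equation}
where we used that $S$ is even. The same bound holds with $k_3$ and $k_4$ exchanged.

Let $d_T=\chi_1(T(k_1+k_3))+\chi_1(T(k_1+k_4))$. By (\ref{t}), for large $T$ we have $1-d_T=b_++b_-$ on $\mathcal M$, with $b\in C_c^\infty(\mathcal D)$ and $0\le b\le1$. Equations (\ref{off}) and (\ref{diagbound}) give $G_P[1]\le2m_0+2c_1m_1$. Letting $c_1\to1$ proves (\ref{goal}).

\subsection{Proof of Eq.~(\ref{bragg})}

Suppose that $S$ has no atoms. Distinct circles $C_q=\{k\in\mathbb S:k\cdot q=\frac12\}$, $q\in\mathbb S$, then intersect in null sets, so only countably many have positive measure. Hence $m_1=\int S(C_q)\,S(dq)=0$. By (\ref{diagbound}) and dominated convergence, $G_P[a\,d_T]\to0$ for every test function $a$. Together with (\ref{off}) and the Riesz representation theorem, this shows that $G_P$ is a finite complex measure carried by the two sheets. On $\mathcal M_\pm$ it equals $\omega_\pm(k_1,k_3)\,dS\,dS$, with $\|\omega_\pm\|_S<\infty$.

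On $\mathcal M$ both $k_1$ and $-k_3$ lie on $C_q$. For a bounded Borel function $\psi(q,k)$ put
\[
\mathcal N(\psi)^2=G_P\big[\psi(q,k_1)\,\bar\psi(q,-k_3)\big].
\]
For smooth $\psi$ this equals $\|P[\psi(k+l,k)]\|^2\ge0$. By approximation, $\mathcal N$ is a Hilbert seminorm on all bounded Borel functions. Functions supported over disjoint sets of $q$ are orthogonal. For $Z\subset\mathbb S$, the number $\mathcal N(1_Z(q))^2$ is the spectral weight of $Pf^2$ in $Z$.

We now use the polynomial partitioning theorem of Guth and Katz \cite{gk}, whose proof by ham-sandwich cuts applies to any finite measure in the plane. For every $n$ it gives a nonzero polynomial of degree at most $n$ such that each component of the complement of its zero set carries at most a fraction $C/n^2$ of the measure. Apply it to the projection of $S$ onto a plane, and lift the components to cells on $\mathbb S$. Since $S$ has no atoms, a fine grid cuts the lifted zero set into finitely many further cells with the same bound.

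The polynomial vanishes identically on only finitely many circles $C_q$. On any other it has at most $2n$ zeros, so that circle meets at most $4n$ cells. Let $Z$ be the sphere with the countably many exceptional $q$, for all $n$, removed. Split $Z$ according to which cells $C_q$ meets. Orthogonality and the triangle inequality give
\[
\mathcal N(1_Z(q))^2\le4n\sum_{\text{cells }c}\mathcal N(1_c(k))^2\le4n\sum_\pm\int_{Y_n}|\omega_\pm|\,dS\,dS,\qquad Y_n=\bigcup_c c\times(-c).
\]
The set $Y_n$ has measure $\sum_cS(c)^2\le C\sigma^4/n^2$. By the Cauchy-Schwarz inequality the right side is at most $C'\sum_\pm\|\omega_\pm1_{Y_n}\|_S$, which tends to zero as $n\to\infty$.

The spectral measure of $Pf^2$ is therefore carried by a countable set, to which $S$ gives no weight. Hence $\av{f^3}=\av{f\,Pf^2}=0$.

\end{document}
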